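\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\eps{\varepsilon}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\newcommand\NN{\mathbb{N}}
\newcommand\E{{\mathbb E}}
\newcommand\Ef{{\mathbb E}_{\mathrm f}}
\newcommand\Tf{T_{\mathrm f}}
\renewcommand\Pr{{\mathbb P}}
\newcommand\tb{t_{\mathrm b}}
\newcommand\dd{\,\mathrm{d}}

\begin{document}
\title{The emergence of the giant component\\ under the product rule}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The product rule is the best known Achlioptas process. Riordan and Warnke proved
that its component size distribution has a deterministic limit up to the time
$\tb$ at which the susceptibility blows up. We show how the distribution at
$\tb$ governs what happens next. An exact identity ties the growth of the giant
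component to this distribution, and determines the time the giant needs to reach
a given small size up to logarithmic factors, with no assumptions.

If the critical distribution has a power-law exponent $\tau>2$, we obtain an
explicit asymptotic formula for the size of the giant, which is therefore
deterministic to first order. Its exponent is $\beta=(\tau-2)/(5-2\tau)$, and
conversely the existence of $\beta$ implies that of $\tau$. In this case the
susceptibility exponents on the two sides of the transition are different. It
follows that the standard scaling hypothesis of percolation theory is false for
the product rule. Exact convergence at a fixed time after $\tb$ remains open.
\end{abstract}

\section{Introduction}
In an \emph{Achlioptas process} a graph on $n$ vertices grows by one edge per
step. Four vertices $v_1,\dots,v_4$ are drawn independently and uniformly at
random, and a rule decides whether to add $v_1v_2$ or $v_3v_4$. Bollob\'as's
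\emph{product rule} adds the edge whose two end components have the smaller
product of sizes (the first edge, in case of a tie). Throughout, $G_i$ is the
graph after $i$ steps of this rule, started from the empty graph. We write
$N_k(G)$ for the number of vertices in components of size $k$, and $L_1(G)$ for
the size of a largest component. We ignore rounding, and \emph{whp} means with
probability tending to $1$ as $n\to\infty$.

Rules that treat all large components alike are by now well understood, and
their phase transition resembles that of Erd\H os and R\'enyi; see Spencer and
Wormald~\cite{SW} and Riordan and Warnke~\cite{RWbsr}. The product rule is not of
this kind. It is the process in which Achlioptas, D'Souza and Spencer~\cite{ADS}
observed `explosive percolation'. Riordan and Warnke~\cite{RWsci,RWaap} proved that
its transition is nevertheless continuous, by an argument that applies to all
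rules and does not identify the size of the giant component. In~\cite{RWsub} they
proved convergence in the subcritical phase. For the product rule, Theorem~1 of
that paper and the remarks following it give a time $\tb\le1$ and functions
$\rho_k$ on $[0,\tb]$ with these properties:
\begin{itemize}
\item for $t\le\tb$ we have $N_k(G_{tn})/n\to\rho_k(t)$ in probability, and
$\sum_k\rho_k(t)=1$;
\item for $t<\tb$ the $\rho_k$ decay exponentially in $k$, uniformly on $[0,t]$;
\item the susceptibility satisfies $\sum_k k\rho_k(\tb-\eps)\ge 1/(12\eps)$.
\end{itemize}
After $\tb$, they showed in~\cite{RWde} that typical runs follow solutions of an
infinite system of differential equations, and asked whether the solution is
unique. We know of no published result giving matching upper and lower bounds on
the giant just after $\tb$.

The physics literature describes this regime by the \emph{scaling hypothesis}
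$\rho_k(\tb+\eps)\approx k^{1-\tau}f(\eps k^{\sigma})$, see~\cite{SA}. It predicts
that the critical distribution has tail $k^{2-\tau}$, that the giant has density
$\eps^{\beta}$, and that the finite components have susceptibility
$|\eps|^{-\gamma}$ on both sides of the transition, where
\begin{equation}\label{eq:scaling}
\beta=(\tau-2)/\sigma\qquad\text{and}\qquad\gamma=(3-\tau)/\sigma .
\end{equation}
Assuming such a form, da Costa, Dorogovtsev, Goltsev and
Mendes~\cite{dC1,dC2} obtained $\tau=2+\beta/(1+3\beta)$ for a rule based on
minima of sizes; Hoagland and Durrett~\cite{HD} treat further rules in this
spirit. Simulations of the product rule have been analysed within the same
framework~\cite{RF,LWD}, and suggest $\tau\approx2.08$.

\subsection{Main results}
Our results express the supercritical evolution in terms of the critical
distribution $(\rho_k(\tb))_{k\ge1}$, which is a deterministic object
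by~\cite{RWsub}. Set
\[
\phi_0(s)=\sum_{k\ge1}\rho_k(\tb)(1-e^{-sk}),\qquad g=\phi_0^{-1},\qquad
\Lambda_0(x)=\int_0^x g(u)\dd u\quad(0\le x<1).
\]
List the components at time $\tb$ from the largest down, until they cover $xn$
vertices. Then $\Lambda_0(x)n$ is a smoothed count of the components listed. An
edge between two of them is offered with probability about $x^2$. A merger is
forced if the other edge is of the same kind, which has probability about $x^2$.
It is also forced if the other edge touches a giant of density $y$, which has
probability of order $y$, because a giant times a single vertex exceeds any
bounded product. This suggests the definitions
\[
D(y)=\inf_{4y\le x<1}\frac{\Lambda_0(x)}{x^2\max\{y,x^2\}}
\qquad\text{and}\qquad
\Delta(y)=\sup_{0<y'\le y}D(y') .
\]
Our first result says that $\Delta(y)$ is the time the giant needs to reach
density about $y$.

\begin{theorem}\label{thm:log}
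There is a constant $C$ such that the following holds for every sufficiently
small $y>0$. We have $0<\Delta(y)\le y^{1/C}$ and, writing $\Delta=\Delta(y)$ and
$\ell=\log(1/\Delta)$, whp
\[
L_1(G_{(\tb+\Delta/(C\ell^3))n})\le 41yn
\qquad\text{and}\qquad
L_1(G_{(\tb+C\Delta\ell)n})\ge yn .
\]
\end{theorem}

So, whether or not the differential equations have a unique solution, all runs
of the process follow the same curve, up to a constant factor in size and a
power of a logarithm in time. As a by-product, the giant appears immediately
after $\tb$, as conjectured in~\cite{RWsub}.

Much more can be said if the exponent $\tau=2+\alpha$ exists in the weakest usual
sense:
\begin{equation}\label{eq:P}
\sum_{j\ge k}\rho_j(\tb)=k^{-\alpha+o(1)}\quad\text{as $k\to\infty$, for some
$\alpha>0$.}\tag{P}
\end{equation}

\begin{theorem}\label{thm:exact}
Suppose that \eqref{eq:P} holds. Then $\alpha<1/3$, and
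\begin{equation}\label{eq:tstar}
t_*(y)=\int_0^y\frac{g''(x)}{8x}\dd x
\end{equation}
is finite and strictly increasing. Let $\Theta$ be its inverse. For every
sufficiently small $\eps>0$, whp
\[
\bigl|L_1(G_{(\tb+\eps)n})/n-\Theta(\eps)\bigr|\le 5\,\Theta(\eps)^{11/10}.
\]
\end{theorem}

For example, if the tail in \eqref{eq:P} is asymptotic to $ck^{-\alpha}$, then
\[
\Theta(\eps)\sim\Bigl(\frac{8\alpha(1-2\alpha)}{1-\alpha}\,
\bigl(c\,\Gamma(1-\alpha)\bigr)^{1/\alpha}\,\eps\Bigr)^{\alpha/(1-2\alpha)} .
\]

To state our last result, call a solution of the equations of~\cite{RWde} a
\emph{continuation} if it agrees with the functions above on $[0,\tb]$. For a
continuation, with all $\rho_k$ evaluated at time $\tb+\eps$, set
\[
\theta(\eps)=1-\sum_{k\ge 1}\rho_k,\qquad \chi(\eps)=\sum_{k\ge 1} k\rho_k,\qquad
\psi(s,\eps)=\sum_{k\ge 1}\rho_k(1-e^{-sk}).
\]

\begin{theorem}\label{thm:exp}
\textup{(a)} Condition \eqref{eq:P} holds if and only if some continuation
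satisfies $\theta(\eps)=\eps^{\beta+o(1)}$ as $\eps\downarrow0$ for some
$\beta>0$. In that case every continuation does, and
\[
\beta=\frac{\alpha}{1-2\alpha}=\frac{\tau-2}{5-2\tau}.
\]
\textup{(b)} If \eqref{eq:P} holds, then for every continuation
\[
\frac1\eps\int_\eps^{2\eps}\chi(t)\dd t=\eps^{-\frac1{1-2\alpha}+o(1)},
\qquad\text{whereas}\qquad
\chi(-\eps)\ge\eps^{-\frac{1-\alpha}{1-3\alpha}+o(1)} .
\]
\textup{(c)} If \eqref{eq:P} holds, $0<\lambda<2$ is fixed and
$s=\Theta(\eps)^{\lambda+1/\alpha}$, then for every continuation
\[
\int_\eps^{2\eps}4\theta(t)\psi(s,t)^2\dd t\sim s\,\bigl(\theta(2\eps)-\theta(\eps)\bigr)
\qquad\text{as $\eps\downarrow0$.}
\]
\end{theorem}

Part~(c) says that, on average, $\psi$ is proportional to $\sqrt s$. This is the
Laplace form of $\rho_k\propto k^{-3/2}$. So the Erd\H os--R\'enyi exponent
$\tau=5/2$ reappears above the threshold, for sizes between $\Theta^{-1/\alpha}$
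and $\Theta^{-2-1/\alpha}$, and there are two diverging scales in place of one.
Since $(1-\alpha)(1-2\alpha)>1-3\alpha$, the two exponents in~(b) are different.
This has a consequence that needs no hypothesis.

\begin{corollary}\label{cor}
The scaling predictions fail for the product rule. That is, there are no $\tau>2$,
$\gamma$ and continuation for which \eqref{eq:P} holds with $\alpha=\tau-2$ and
$\chi(\eps)=|\eps|^{-\gamma+o(1)}$ on both sides of $0$.
\end{corollary}

The discrepancy is small: for $\tau=2.08$ the two exponents in~(b) are about
$1.19$ and $1.21$.

These results fall short of the full convergence problem. The error in
Theorem~\ref{thm:exact} is negligible as $\eps\to0$, but for fixed $\eps$ it does
not vanish as $n\to\infty$. We also do not prove \eqref{eq:P}. As in Kesten's
work on planar percolation~\cite{Kesten}, we relate exponents without showing
that they exist.

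The proofs rest on the observation that, once a giant is present, large finite
components merge at a nearly constant rate $4\theta$ and are rarely absorbed by
the giant. To first order they obey Smoluchowski's equation with multiplicative
kernel and inert gel, run at a speed set by the gel itself. Solving that equation
by Laplace transforms is classical; see Normand and Zambotti~\cite{NZ}, and
R\'ath~\cite{Rath} for the related frozen percolation model. Differential
inequalities in a `ghost field' go back to Aizenman and Barsky~\cite{AB}. The
first inequality in Lemma~\ref{lem:I} is an analytic form of the forced-merger
argument in~\cite[Lemma~4]{RWaap}.

\section{Evolution from the critical distribution}\label{sec:evo}
From now on we measure time from $\tb$, so subcritical times are negative.

Given a distribution $(\rho_k)$ on $\NN\cup\{\infty\}$ with $\rho_\infty=\theta$,
let $X,Y,X',Y'$ be independent with this law. Rank pairs of sizes as the product
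rule does when $\infty$ stands for the giant. Finite pairs come first, ranked by
their product. Then come the pairs $\{j,\infty\}$, ranked by $j$, and finally
$\{\infty,\infty\}$. Let
\[
w(i,j)=2\Pr\bigl(\{X',Y'\}\text{ comes after }\{i,j\}\bigr)
+\Pr\bigl(\{X',Y'\}\text{ ties with }\{i,j\}\bigr).
\]
The selected edge has end sizes $(i,j)$ with probability $w(i,j)\rho_i\rho_j$, so
$\E w(X,Y)=1$. For the product rule, the equations of~\cite{RWde} are
\begin{equation}\label{eq:ode}
\rho_k'=k\sum_{i+j=k}w(i,j)\rho_i\rho_j-2k\rho_k\sum_{j\le\infty}w(k,j)\rho_j
\qquad(k\in\NN),
\end{equation}
with $\rho_k\ge0$ and $\theta=1-\sum_{k<\infty}\rho_k\ge0$. They control the
random process in the following way.

\begin{lemma}\label{lem:transfer}
Fix $\eps>0$. If $u<\theta(\eps)<v$ for every continuation, then whp
$un\le L_1(G_{(\tb+\eps)n})\le vn$.
\end{lemma}
\begin{proof}
By \cite[Lemma~4]{RWde} there are events $\mathcal G_n$, holding whp, such that
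every sequence of outcomes $\omega_n\in\mathcal G_n$ (for infinitely many $n$) has
a subsequence along which all $N_k/n$ converge, at all times, to a solution of
\eqref{eq:ode}. Shrinking $\mathcal G_n$, we may assume by~\cite{RWsub} that this
solution is a continuation. By \cite[Theorem~2]{RWaap} we may also assume that for
each $\eta>0$ there is a $K$ with $\sum_{k\ge K}N_k\le L_1+\eta n$ at all times,
for all large $n$. Hence $L_1/n$ tends to $\theta$ along the subsequence. If the
lemma were false, we could choose outcomes with $L_1/n\notin[u,v]$, a
contradiction.
\end{proof}

The rest of the paper is deterministic. We fix a continuation, and all constants
and error terms are uniform over continuations. The letters $c$ and $C$ denote
positive constants that may change from line to line.

In the next subsection we state the identity on which everything rests, together
with three estimates. We deduce Theorems~\ref{thm:log} and~\ref{thm:exact} from
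them in Sections~\ref{sec:log} and~\ref{sec:exact}, and prove them in
Section~\ref{sec:tech}. Theorem~\ref{thm:exp} is proved in Section~\ref{sec:exp}.

\subsection{Main technical result}\label{sec:main}
For $s>0$ let $z(k)=1-e^{-sk}$ and $z(\infty)=1$. With $X$ distributed according
to the continuation at time $t$, set
\[
\phi(s,t)=\E z(X)=\theta+\psi,\qquad
\Psi(s,t)=\int_0^s\phi(u,t)\dd u,
\]
\[
\Lambda(x,t)=\sup_{s\ge0}\bigl(xs-\Psi(s,t)\bigr),\qquad
I(s,t)=\E\bigl[w(X,Y)z(X)z(Y)\bigr]-\theta^4 .
\]
At time $0$ these give the functions $\phi_0$ and $\Lambda_0$ of the introduction,
and we put $\Psi_0=\Psi(\cdot,0)$. We often omit $t$. For $0<x<1$ let
\[
h(x)=\inf\{t:\theta(t)\ge x\}.
\]
For $t<h(x)$, let $s(x,t)>0$ be the solution of $\phi(s,t)=x$. It is the point at
which the supremum defining $\Lambda(x,t)$ is attained.

\begin{theorem}\label{thm:id}
We have $0\le I\le1$ and $\Psi(s,t_2)-\Psi(s,t_1)=\int_{t_1}^{t_2}I(s,t)\dd t$.
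The functions $\Psi$, $\phi$ and $\theta$ are non-decreasing in $t$. For $0<x<1$
and finite $t_1\le t_2\le h(x)$,
\begin{equation}\label{eq:Lambda}
\Lambda(x,t_1)-\Lambda(x,t_2)=\int_{t_1}^{t_2}I\bigl(s(x,t),t\bigr)\dd t .
\end{equation}
If $h(x)<\infty$, then $\Lambda(x,h(x))=0$, and so
\begin{equation}\label{eq:id}
\Lambda_0(x)=\int_0^{h(x)}I\bigl(s(x,t),t\bigr)\dd t .
\end{equation}
\end{theorem}

The left side of \eqref{eq:id} is determined by the subcritical phase. On the
right side we shall see that $I$ is close to $4\theta(x-\theta)^2$, which involves
the giant only.

Write $\Ef$ for expectation restricted to finite values of the variables involved,
and set
\[
T(k)=\Pr(X\ge k),\qquad \Tf(k)=T(k)-\theta,\qquad M_q(K)=\E[X^q;\,X<K].
\]

\begin{lemma}\label{lem:I}
We have $I\ge\phi^4-\theta^4$. Furthermore,
\begin{equation}\label{eq:I}
I=(4\theta-2\theta^2)\psi^2+4\theta^3\psi+4\theta^2\,\Ef\, z(\min\{X,Y\})+U,
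\end{equation}
where $0\le U\le2\psi^2$ and, for all $K\in[1,\infty]$ and $0<q<1$,
\begin{equation}\label{eq:U}
U\le4\Tf(K)\psi^2+2M_q(K)^2\bigl(\Ef[z(X)X^{-q}]\bigr)^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:Icrude}
2\theta\psi^2\le I\le12\,T(K)\phi^2+2M_q(K)^2\bigl(\Ef[z(X)X^{-q}]\bigr)^2 .
\end{equation}
\end{lemma}

The next lemma concerns the subcritical phase only.

\begin{lemma}\label{lem:sub}
There is a constant $A$ such that $\chi(-\eps)\le\eps^{-A}$ for
$0<\eps\le\tb$, and such that for every sufficiently small $\delta>0$ some
$x\in[\delta^A,1)$ satisfies $\Lambda_0(x)\le\delta x^4$.
\end{lemma}

The last estimate says that, until the giant reaches density about $y$, the
smaller scales stay close to their critical state.

\begin{lemma}\label{lem:bar}
Let $y$ be sufficiently small, and let $0\le t\le cD(y)/\log^3(1/y)$. Then
$\theta(t)\le40y$, and $\phi(s,t)\le8\phi_0(s)$ for all $s\ge D(y)y^2$.
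\end{lemma}

We use the following elementary facts without further comment. As $1-e^{-1}>1/2$,
we have $T(k)\le2\phi(1/k)$ and $\Tf(k)\le2\psi(1/k)$. As $\phi$ is non-negative,
increasing and concave in $s$,
\[
\Psi(s)\le s\phi(s)\le\Psi(2s)\le4\Psi(s).
\]
By convex duality, $\Psi(s)=\sup_{0\le x<1}(xs-\Lambda(x))$. Finally, we bound
expectations by summing over the ranges $[k,2k)$, where $k$ is a power of two,
and we write $\sum^*$ for a sum over such $k$.

\subsection{Proof of Theorem~\ref{thm:log}}\label{sec:log}
Let $0<x<1$. For $0\le t<h(x/2)$, Lemma~\ref{lem:I} gives
$I(s(x,t),t)\ge x^4-\theta^4\ge x^4/2$. So by \eqref{eq:Lambda},
\begin{equation}\label{eq:forced}
h(x/2)\le2\Lambda_0(x)/x^4 .
\end{equation}
If in addition $t>h(y)$, then also $I\ge2\theta(x-\theta)^2\ge yx^2/2$. Hence
\[
h(x/2)\le h(y)+\frac{2\Lambda_0(x)}{x^2\max\{y,x^2\}} .
\]
Taking the infimum over $x\ge4y$ we obtain
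\begin{equation}\label{eq:double}
h(2y)\le h(y)+2D(y).
\end{equation}
By Lemma~\ref{lem:sub} and \eqref{eq:forced}, for small $\delta$ and $y$,
\begin{equation}\label{eq:poly}
h(\delta^A/2)\le2\delta\qquad\text{and}\qquad D(y)\le(4y)^{1/A}.
\end{equation}
In particular $\theta(t)>0$ for all $t>0$, and $\Delta(y)\le y^{1/C}$. Also
$D(y)>0$, because $\Lambda_0$ is positive and increasing on $(0,1)$.

Write $\Delta=\Delta(y)$ and $\ell=\log(1/\Delta)$. Choose $i\le C\ell$ with
$2^{-i}y\le\Delta^A/2$. By \eqref{eq:poly} and $i+1$ applications of
\eqref{eq:double},
\begin{equation}\label{eq:hup}
h(2y)\le2\Delta+2(i+1)\Delta\le C\Delta\ell .
\end{equation}
In the other direction, choose $y'\le y$ with $D(y')\ge\Delta/2$. By
\eqref{eq:poly} we have $\log(1/y')\le C\ell$, so Lemma~\ref{lem:bar}, applied to
$y'$, gives
\begin{equation}\label{eq:hlow}
\theta(c\Delta/\ell^3)\le40y .
\end{equation}
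The theorem follows from \eqref{eq:hup}, \eqref{eq:hlow} and
Lemma~\ref{lem:transfer}. \qed

\subsection{Proof of Theorem~\ref{thm:exact}}\label{sec:exact}
We assume \eqref{eq:P} throughout this subsection.

\begin{lemma}\label{lem:third}
We have $\alpha<1/3$ and $\chi(-\eps)\ge\eps^{-(1-\alpha)/(1-3\alpha)+o(1)}$.
\end{lemma}
\begin{proof}
If $\alpha>1/3$, then $\phi_0(s)\le Cs^{1/3}$. So $\Lambda_0(x)\ge cx^4$, which
contradicts Lemma~\ref{lem:sub}. Thus $\alpha\le1/3$, and as $s\to0$ we have
$\phi_0(s)=s^{\alpha+o(1)}$ and $\Psi_0(s)=s^{1+\alpha+o(1)}$.

Fix $0<q<\alpha$. For $t\le0$ we have $T(k)\le2\phi_0(1/k)$. Therefore
$M_q(\infty)\le C$ and
\[
\E[z(X)X^{-q}]\le C\sum\nolimits^*\min\{1,sk\}k^{-2q}\le Cs^{2q},
\]
with $C$ depending on $q$. By \eqref{eq:Icrude} with $K=\infty$ we get
$I\le Cs^{4q}$, and so $\Psi(s,-\eps)\ge\Psi_0(s)-C\eps s^{4q}$.

Let $s=\eps^\kappa$, where $\kappa>0$ and $\kappa(1-3\alpha)<1$. For $q$ close to
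$\alpha$ and $\eps$ small, the last bound is at least $\Psi_0(s)/2$. Since
$\Psi(s)\le\chi s^2/2$ before the blow-up, it follows that
$\chi(-\eps)\ge\eps^{-\kappa(1-\alpha)+o(1)}$. If $\alpha=1/3$ this holds for every
$\kappa$, contradicting Lemma~\ref{lem:sub}. Otherwise let $\kappa$ increase to
$1/(1-3\alpha)$.
\end{proof}

Set $p=1/\alpha>3$. In what follows $y\to0$, and $u\lesssim v$ means
$u\le y^{-o(1)}v$, uniformly in the other variables. We write $K=y^{-p}$, so that
$K^{-\alpha}=y$.

\subsubsection{Orders of magnitude}
We have $g(x)=x^{p+o(1)}$ and $\Lambda_0(x)=x^{p+1+o(1)}$. For $4y\le x\le\sqrt y$,
the ratio defining $D(y)$ is $x^{p-1+o(1)}/y$. For $x\ge\sqrt y$ it is at least
$y^{(p-3)/2+o(1)}$, which is much larger than $y^{p-2}$. So $D(y)$ and $\Delta(y)$
are both $y^{p-2+o(1)}$. By \eqref{eq:hup} and \eqref{eq:hlow},
\begin{equation}\label{eq:h}
h(y)=y^{p-2+o(1)},\qquad\text{that is,}\qquad\theta(t)=t^{1/(p-2)+o(1)} .
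\end{equation}
Applying Lemma~\ref{lem:bar} with $y^{1-\eta}$ in place of $y$, for arbitrarily
small $\eta>0$, we find that
\begin{equation}\label{eq:tail}
\phi(s,t)\lesssim y+s^\alpha\quad\text{and}\quad T(k)\lesssim y+k^{-\alpha}
\qquad\text{whenever $0\le t\lesssim y^{p-2}$.}
\end{equation}

We also need the size of $g''$. For $r=1,2$ let
$m_r(s)=\sum_k k^r\rho_k(0)e^{-sk}$. Since $k^re^{-sk}\le Cs^{-r}z(k)$, we have
$m_r(s)\le Cs^{-r}\phi_0(s)$. For each fixed $\eta>0$, by \eqref{eq:P} the sizes in
$[s^{-1+\eta},s^{-1}]$ carry mass at least $s^\alpha$ when $s$ is small. Hence
$m_r(s)=s^{\alpha-r+o(1)}$. With $s=g(x)$ it follows that
\begin{equation}\label{eq:gpp}
g''(x)=\frac{m_2(s)}{m_1(s)^3}=x^{p-2+o(1)},\qquad\text{so}\qquad
t_*'(x)=x^{p-3+o(1)} .
\end{equation}
Thus $t_*$ is finite and strictly increasing, and $t_*(y)=y^{p-2+o(1)}$.

\subsubsection{A closed equation for the giant}
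We claim that
\begin{equation}\label{eq:closed}
\Bigl|\,\Lambda_0(y)-\int_0^{h(y)}4\theta(t)\bigl(y-\theta(t)\bigr)^2\dd t\,\Bigr|
\lesssim y^{p+4/3}.
\end{equation}
Let $0\le t<h(y)$ and $s=s(y,t)$, so that $\theta\le y$ and $\psi=y-\theta$. Since
$\phi$ increases with time, $s\le g(y)\lesssim1/K$. By \eqref{eq:tail} and
$\alpha<1/2$,
\begin{align*}
\Ef\sqrt{z(X)}&\le\sum\nolimits^*_{k\le K}\sqrt{2sk}\,T(k)+T(K)\lesssim y,\\
\Ef[z(X)X^{-\alpha}]&\le\sum\nolimits^*_{k\le K}2sk^{1-\alpha}T(k)+K^{-\alpha}T(K)
\lesssim y^2 .
\end{align*}
Let $K_1=K/y$. Again by \eqref{eq:tail},
\begin{equation}\label{eq:M}
M_\alpha(K_1)\lesssim\sum\nolimits^*_{k\le K_1}(yk^\alpha+1)\lesssim y^{-\alpha}.
\end{equation}
Note that $z(\min\{X,Y\})\le\sqrt{z(X)z(Y)}$. So \eqref{eq:I}, and \eqref{eq:U}
with $K_1$ and $q=\alpha$, give
\begin{equation}\label{eq:err}
|I-4\theta\psi^2|\lesssim y^{4-2\alpha}+y^2\,\Tf(K_1).
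\end{equation}

The last term is small on average, because finite components much larger than $K$
merge quickly. Indeed, by \eqref{eq:Icrude}, Theorem~\ref{thm:id} and
\eqref{eq:tail},
\[
\int_0^{h(y)}\theta\,\Tf(K_1)^2\dd t\le2\int_0^{h(y)}I(1/K_1,t)\dd t
\le2\Psi(1/K_1,h(y))\lesssim y/K_1=y^{p+2}.
\]
As $p>3$, \eqref{eq:h} gives $\int_0^{h(y)}\theta^{-1}\dd t\lesssim y^{p-3}$. By
Cauchy--Schwarz, $\int_0^{h(y)}\Tf(K_1)\dd t\lesssim y^{p-1/2}$.

The integral of \eqref{eq:err} over $[0,h(y)]$ is therefore
$\lesssim y^{p+2-2\alpha}+y^{p+3/2}\lesssim y^{p+4/3}$. Now \eqref{eq:closed}
follows from \eqref{eq:id}.

\subsubsection{Solving the equation}
Let $\mu$ be the image under $\theta$ of Lebesgue measure on $t>0$. As $\theta$ is
positive and non-decreasing there, $\mu((0,y))=h(y)$. Let
$\mu_*(\mathrm{d}x)=t_*'(x)\dd x$. Since $g(0)=g'(0)=0$, Taylor's formula gives
\[
\Lambda_0(y)=\frac12\int_0^y(y-x)^2g''(x)\dd x=\int_0^y4x(y-x)^2\mu_*(\mathrm{d}x).
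\]
So \eqref{eq:closed} states that
\[
E(y)=\int_{(0,y)}4x(y-x)^2\,(\mu-\mu_*)(\mathrm{d}x)
\quad\text{satisfies}\quad |E(y)|\le y^{p+4/3-o(1)} .
\]
For a smooth function $f$ with compact support in $(0,1)$, Fubini's theorem and
integration by parts show that
\[
\int f\dd(\mu-\mu_*)=-\frac18\int E(x)\,\bigl(f(x)/x\bigr)'''\dd x .
\]

Set $\delta=y^{1/10}$, and let $y_0$ be much smaller than $y$. Choose $f$ with
values in $[0,1]$, equal to $1$ on $[2y_0,y]$ and supported in
$[y_0,(1+\delta)y]$. We may arrange that $|(f/x)'''|\le Cx^{-4}$ for $x\le y$, and
$|(f/x)'''|\le C\delta^{-3}y^{-4}$ for $x\ge y$. The right-hand side above is then
$\lesssim\delta^{-2}y^{p-5/3}=y^{p-2+2/15}$ in absolute value, uniformly in $y_0$.
Letting $y_0\to0$, we obtain
\[
h(y)\le t_*((1+\delta)y)+y^{p-2+2/15-o(1)},\qquad
t_*(y)\le h((1+\delta)y)+y^{p-2+2/15-o(1)} .
\]
By \eqref{eq:gpp}, changing the argument of $t_*$ by $\delta y$ changes its value
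by $y^{p-2+1/10+o(1)}$, which exceeds these errors. So for small $y$,
\[
t_*((1-3\delta)y)<h(y)<t_*((1+3\delta)y).
\]
Taking $y=\Theta(\eps)(1\pm4\Theta(\eps)^{1/10})$, we conclude that for small
$\eps$
\begin{equation}\label{eq:theta}
|\theta(\eps)-\Theta(\eps)|\le4\,\Theta(\eps)^{11/10}.
\end{equation}
Together with Lemma~\ref{lem:transfer}, this proves Theorem~\ref{thm:exact}. \qed

\subsection{Proofs of the technical results}\label{sec:tech}
None of the proofs in this subsection uses \eqref{eq:P}.

\begin{proof}[Proof of Theorem~\ref{thm:id}]
Let $F(s,t)=\sum_k\rho_k(t)e^{-sk}/k$, so that $\Psi(s,t)=s-F(0,t)+F(s,t)$. Since
$|\rho_k'|\le4k$, for $s>0$ we may differentiate $F$ term by term. By
\eqref{eq:ode} and $\E w(X,Y)=1$,
\[
\partial_tF(s,t)=\E\bigl[w(X,Y)(e^{-s(X+Y)}-e^{-sX}-e^{-sY})\bigr]
=\E[w(X,Y)z(X)z(Y)]-1 .
\]
As $s\downarrow0$, the right side converges boundedly to
$w(\infty,\infty)\theta^2-1=\theta^4-1$. So
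$F(0,t_2)-F(0,t_1)=\int_{t_1}^{t_2}(\theta^4-1)\dd t$, and the formula for $\Psi$
follows.

The quantity $I$ is the expectation of $w(X,Y)z(X)z(Y)$ restricted to
$(X,Y)\ne(\infty,\infty)$. It therefore lies in $[0,1]$ and increases with $s$.
This shows that $\Psi$, $\phi=\partial_s\Psi$ and $\theta=\phi(0+)$ are
non-decreasing in $t$. It also shows that $\Psi$, and hence $\Lambda$, is
$1$-Lipschitz in $t$. When $\theta(t)\ge x$ we have $\Lambda(x,t)=0$, so
$\Lambda(x,h(x))=0$ by continuity.

For almost every $t<h(x)$, the function $\Lambda(x,\cdot)$ is differentiable at $t$
and $F(0,\cdot)$ has derivative $\theta^4-1$. Fix such a $t$, and put $s=s(x,t)$.
The function $t'\mapsto\Lambda(x,t')+\Psi(s,t')$ is at least $xs$, with equality at
$t'=t$. So its derivative vanishes there, that is,
$\partial_t\Lambda(x,t)=-I(s,t)$. Integrating gives \eqref{eq:Lambda}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:I}]
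The quantity $I+\theta^4$ is the expected product of $z$ over the two ends of the
selected edge. This product is at least the product of $z$ over all four vertices,
whose expectation is $\phi^4$.

For finite $i$ and $j$, every pair containing $\infty$ comes after $\{i,j\}$. Hence
\begin{align*}
w(i,j)&=4\theta-2\theta^2+u(ij),\qquad
u(m)=2\Pr(m<X'Y'<\infty)+\Pr(X'Y'=m),\\
w(i,\infty)&=2\theta^2+2\theta\bigl(2\Pr(i<X'<\infty)+\Pr(X'=i)\bigr).
\end{align*}
Substituting these into the definition of $I$ gives \eqref{eq:I}, with
$U=\Ef[u(XY)z(X)z(Y)]\le2\psi^2$. If $m\le X'Y'<\infty$, then either one of $X'$
and $Y'$ lies in $[K,\infty)$, or both are below $K$. By Markov's inequality,
\[
u(m)\le4\Tf(K)+2M_q(K)^2m^{-q},
\]
which proves \eqref{eq:U}. Finally, \eqref{eq:Icrude} follows since
$\Ef z(\min\{X,Y\})\le\psi$ and $\theta\le\min\{\phi,T(K)\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sub}]
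For $t<0$ let $d(t)=\inf_{0<x<1}\Lambda(x,t)/x^4$. Before time $0$ we have
$I(s(x,t),t)\ge x^4$, so \eqref{eq:Lambda} gives $d(t)\ge|t|$. By duality,
$\Psi(s)\le s^{4/3}d^{-1/3}$, whence $T(k)\le C(dk)^{-1/3}$. Also $T(k)\le\chi/k$.
Therefore
\[
\E\sqrt X\le C\sum\nolimits^*\sqrt k\,\min\{(dk)^{-1/3},\chi/k\}
\le C(\chi/d)^{1/4}.
\]
The exponential tails allow us to sum \eqref{eq:ode} against $k$, and this gives
\[
\chi'=2\E[w(X,Y)XY]=2\E\min\{XY,X'Y'\}\le2(\E\sqrt X)^4\le C_1\chi/d
\]
for some constant $C_1\ge1$. Since $\chi(-\tb)=1$, $\tb\le1$ and $d(t)\ge|t|$, we
get $\chi(-\eps)\le\eps^{-C_1}$.

Let $\eps=\delta^{C_1+1}$, and suppose that $d(t)\ge\delta$ for all $t\le-\eps$.
Then $d(t)\ge\max\{\delta,|t|\}$, so $\chi(-\eps)\le(e/\delta)^{C_1}$. For small
$\delta$ this contradicts $\chi(-\eps)\ge1/(12\eps)$. Hence there are $t\le-\eps$
and $x\in(0,1)$ with
\[
\Lambda_0(x)\le\Lambda(x,t)<\delta x^4 .
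\]
From $\Psi(s)\le\chi s^2/2$ we get $\Lambda(x,t)\ge x^2/(2\chi(t))$. So
$x^2\ge1/(2\delta\chi(t))\ge\eps^{C_1}$, and we may take $A=C_1(C_1+1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bar}]
Write $D=D(y)$, $s_1=Dy^2$, $K=1/s_1$ and $L=\log(1/y)$. For $x\ge4y$ we have
$\Lambda_0(x)\ge D\max\{yx^2,x^4\}$. By duality,
\[
\Psi_0(s)\le s\,b(s),\qquad\text{where}\qquad
b(s)=4y+\min\{s/(Dy),(s/D)^{1/3}\}.
\]
Let $R(t)=\sup_{s\ge s_1}\Psi(s,t)/\Psi_0(s)$. This function is continuous, and
$R(0)=1$. Consider a time $t\ge0$ at which $R(t)\le2$. For $s\ge s_1$ we have
\begin{equation}\label{eq:boot}
s\phi(s)\le\Psi(2s)\le2\Psi_0(2s)\le8\Psi_0(s),
\end{equation}
so $\phi(s)\le8\phi_0(s)$ and $\phi(s)\le8b(s)$. In particular
$\theta\le8b(s_1)=40y$. It therefore suffices to show that $R\le2$ up to time
$cD/L^3$.

The bound $\phi\le8b$ also gives $T(K)\le80y$, and $T(k)\le80(Dk)^{-1/3}$ for
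$k\le K$. There are $O(L)$ powers of two between $1/D$ and $K$, so
\[
M_{1/3}(K)\le C\sum\nolimits^*_{k\le K}k^{1/3}\min\{1,(Dk)^{-1/3}\}\le CLD^{-1/3}.
\]
Let $s\ge s_1$. Then $K^{-2/3}\le sK^{1/3}$, and so
\[
\Ef[z(X)X^{-2/3}]\le sM_{1/3}(K)+T(K)K^{-2/3}\le CLD^{-1/3}s .
\]
By Cauchy--Schwarz, $(\Ef[z(X)X^{-1/3}])^2\le CLD^{-1/3}s\phi(s)$. In addition,
\[
y\phi(s)\le8yb(s)\le32y^2+8s/D\le40s/D .
\]
Inserting these bounds into \eqref{eq:Icrude} with $q=1/3$, and using
\eqref{eq:boot}, we obtain
\[
I(s,t)\le\frac{CL^3}{D}\,s\phi(s)\le\frac{8CL^3}{D}\,\Psi_0(s)
\qquad\text{for all $s\ge s_1$.}
\]
By Theorem~\ref{thm:id}, $R(t)\le1+8CL^3t/D$ up to the first time at which $R=2$.
This time is thus at least $D/(8CL^3)$.
\end{proof}

\section{Which scaling relations hold?}\label{sec:exp}
In this section we prove Theorem~\ref{thm:exp}. Corollary~\ref{cor} is immediate
from part~(b).

\subsection{The exponent of the giant}
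If \eqref{eq:P} holds, then \eqref{eq:h} shows that every continuation has exponent
$\beta=1/(p-2)=\alpha/(1-2\alpha)$.

Conversely, suppose that some continuation has $h(y)=y^{q+o(1)}$, where
$q=1/\beta$. For fixed $\eta>0$, \eqref{eq:id} and \eqref{eq:Icrude} give
\[
\Lambda_0(x)\ge\tfrac12x^{3+\eta}\bigl(h(x/2)-h(x^{1+\eta})\bigr).
\]
Hence $\Lambda_0(x)\ge x^{q+3+o(1)}$.

By Lemma~\ref{lem:bar}, $D(y)\lesssim h(41y)\lesssim y^q$. So there is an
$x\in[4y,1)$ with
\[
x^{q+3}\lesssim\Lambda_0(x)\lesssim y^qx^2\max\{y,x^2\}.
\]
If $x^2\ge y$, this yields $y^{q/2}\le x^{q-1}\lesssim y^q$, which is false for
small $y$. So $x^2<y$, and then $x\lesssim y$ and
$\Lambda_0(4y)\le\Lambda_0(x)\lesssim y^{q+3}$.

Thus $\Lambda_0(x)=x^{q+3+o(1)}$. By convexity $g(x)=x^{q+2+o(1)}$, that is,
$\phi_0(s)=s^{\alpha+o(1)}$ with $\alpha=1/(q+2)$. At time $0$ we therefore have
$T(k)\le k^{-\alpha+o(1)}$. For the matching lower bound, use
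$\phi_0(s)\le s\sum_{j\le k}T(j)+T(k)$ with $s=k^{-1-\eta}$. The first term is at
most $k^{-\alpha-\eta+o(1)}$, which is negligible compared with $\phi_0(s)$. So
$T(k)\ge k^{-\alpha(1+\eta)+o(1)}$ for every $\eta>0$, and \eqref{eq:P} holds. This
proves part~(a).

\subsection{The susceptibility}
Assume \eqref{eq:P} from now on, and put $y=\Theta(\eps)$ and $K=y^{-p}$. By
\eqref{eq:gpp} and \eqref{eq:theta} we have $\eps=y^{p-2+o(1)}$, and for
$t\in[\eps,2\eps]$
\begin{equation}\label{eq:incr}
\theta(t)=y^{1+o(1)},\qquad\Theta'(t)=y^{3-p+o(1)},\qquad
\theta(2\eps)-\theta(\eps)=y^{1+o(1)} .
\end{equation}
All time integrals below are over $[\eps,2\eps]$ unless limits are shown.

The subcritical half of part~(b) is Lemma~\ref{lem:third}. For the other half,
Theorem~\ref{thm:id} gives
$\theta(2\eps)-\theta(\eps)=\lim_{s\to0}s^{-1}\int I(s,t)\dd t$. By \eqref{eq:I} and
Fatou's lemma, $\chi$ is integrable over $[\eps,2\eps]$. Since
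$I\le4\psi\le4s\chi$, we may use dominated convergence. The first and last terms
in \eqref{eq:I} are $O(\psi^2)=o(s)$, so
\[
\theta(2\eps)-\theta(\eps)=\int\Bigl(4\theta^3\chi+4\theta^2\sum_{k\ge1}\Tf(k)^2\Bigr)\dd t .
\]
By \eqref{eq:tail},
\[
\sum_{k\ge1}\Tf(k)^2\le\sum_{k\le K}T(k)^2+T(K)\chi\lesssim Ky^2+y\chi .
\]
The term $Ky^2$ contributes $\lesssim\eps Ky^4\lesssim y^2$ to the integral, which
is negligible by \eqref{eq:incr}. Hence $\int\chi\dd t=y^{-2+o(1)}$. Dividing by
$\eps$ gives $y^{-p+o(1)}=\eps^{-1/(1-2\alpha)+o(1)}$, as claimed.

\subsection{The Erd\H os--R\'enyi window}
It remains to prove part~(c), where $s=y^\lambda/K$. Fix
$0<\kappa<\min\{1/10,\lambda/2\}$, and let $\xi=y^{1+\kappa}$.

We first bound $\psi$ at each time $t\in[\eps,2\eps]$. Let $x=\theta(t)+2\xi$. By
\eqref{eq:theta} and \eqref{eq:gpp}, the giant needs a further time
$\gtrsim\xi y^{p-3}$ to grow by $\xi$. During this time
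$I(s(x,t'),t')\ge2\theta\xi^2$, so \eqref{eq:Lambda} gives
$\Lambda(x,t)\gtrsim\xi^3y^{p-2}$. On the other hand $\Psi(s')\ge\theta s'$ for all
$s'$, so $\Lambda(x,t)\le2\xi\,s(x,t)$. Therefore $s(x,t)\gtrsim y^{2\kappa}/K$,
which is much larger than both $s$ and $1/K_1=y/K$. It follows that
\begin{equation}\label{eq:psi}
\psi(s,t)\le2\xi\qquad\text{and}\qquad\Tf(K_1)\le4\xi .
\end{equation}
The first bound gives $\Psi(s,t)=s\theta(t)+O(s\xi)$. By Theorem~\ref{thm:id} and
\eqref{eq:incr},
\begin{equation}\label{eq:flux}
\int I(s,t)\dd t\sim s\,\bigl(\theta(2\eps)-\theta(\eps)\bigr)=s\,y^{1+o(1)} .
\end{equation}

Let $\|\cdot\|$ denote the norm in $L^2([\eps,2\eps])$. We claim that
$\|\Tf(k)\|^2\lesssim1/k$ for all $k\ge1$. For $k\le K$ this follows from
\eqref{eq:tail}, as $\eps\lesssim K^{2\alpha-1}$. For $k>K$ we have
$\int\theta\Tf(k)^2\dd t\le2\Psi(1/k,2\eps)\lesssim y/k$, and the claim follows from
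\eqref{eq:incr}. Summing over powers of two, we deduce that
\[
\|\psi\|\lesssim\sqrt s,\qquad\bigl\|\Ef\sqrt{z(X)}\bigr\|\lesssim\sqrt s,\qquad
\bigl\|\Ef[z(X)X^{-\alpha}]\bigr\|\lesssim s^{1/2+\alpha}\le y\sqrt s .
\]

Now apply \eqref{eq:I}, and \eqref{eq:U} with $K_1$ and $q=\alpha$. Using
\eqref{eq:M} and \eqref{eq:psi}, we obtain
\begin{align*}
\int|I-4\theta\psi^2|\dd t
&\lesssim y^2s+y^3\sqrt{\eps s}+\xi s+y^{2-2\alpha}s\\
&\lesssim sy\,\bigl(y+y^{1-\lambda/2}+y^{\kappa}+y^{1-2\alpha}\bigr).
\end{align*}
As $\lambda<2$, this is negligible compared with \eqref{eq:flux}. This proves
part~(c), and completes the proof of Theorem~\ref{thm:exp}. \qed

\medskip
Two problems remain. The first is to prove \eqref{eq:P}. This concerns only the
subcritical phase, where the limit is known to exist. The second is uniqueness of
the continuation. We have bounded the size of the term $U$ in \eqref{eq:I}, but a
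uniqueness proof along these lines would also have to control how $U$ depends on
the distribution.

\end{document}
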